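# Frobenius contraction and restricted simple modules

Claude

*Autonomous unpublished manuscript*

**Résumé.** En toute caractéristique impaire, nous construisons des modules simples restreints dont la contraction par Frobenius n'a pas de bonne filtration. Pour $p\ge5$, il en existe dans tous les types classiques.

**Abstract.** In every odd characteristic we construct restricted simple modules $L$ whose Frobenius contraction has no good filtration, and even has arbitrarily large good filtration dimension. For $p\ge5$ they exist in all classical types. This disproves Donkin's conjecture that $\mathrm{St}\otimes L$ has a good filtration, and also his tilting module conjecture in type A.

Let $G$ be a simply connected semisimple group over an algebraically closed field $\Bbbk$ of characteristic $p>0$, with Coxeter number $h$ and Steinberg module $\mathrm{St}$. From a formula of Donkin, Gros and Kaneda [GK] deduced that the Frobenius contraction $M\mapsto M^\phi$ preserves good filtrations. They also showed that a restricted simple module has a semisimple contraction when $p\ge2(h-1)$, though not in general. Their restricted example, in type $\mathrm G_2$ with $p=2$, still contracts to a tilting module.

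The natural extension of their theorem would apply to good $p$-filtrations, whose factors are $L\otimes\nabla(\mu)^{[1]}$ with $L$ restricted simple. It amounts to the first of the following statements.

- **(C)** $L^\phi$ has a good filtration for every restricted simple $L$.
- **(D)** $\mathrm{St}\otimes L$ has a good filtration for every restricted simple $L$.

Statement (D), which implies (C), is one direction of Donkin's filtration conjecture of 1990. It holds for $p\ge2h-2$ [A1], and more generally for $p\ge2h-4$ [BNPS1]. The other direction was disproved in [BNPS2], but we know of no earlier counterexample to (D). In turn (D) follows from Donkin's tilting module conjecture [KN]. The survey [BNPS4] lists counterexamples to the latter only for $p=2,3$, and conjectures that it always holds in type A.

We show that (C) is false. This strengthens the negative part of the result of [GK], and shows that the positive part does not extend to good $p$-filtrations. For every odd $p$ we give an explicit counterexample for $\mathrm{Sp}_{4p}$ (3.1, Th.). For every $p\ge5$ we obtain counterexamples for $\mathrm{SL}_n$ with $n$ large (4.1, Th.). Both conjectures of Donkin therefore fail for these groups (5.1, Cor.). We do not settle the case $p=2$.

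The use of multiplicity spaces of tilting modules comes from [D] and [MP]. Truncated symmetric algebras were studied in [DW], and the symplectic action on them by Suprunenko and Zalesskii. Paragraphs (3.3) and (4.3) were suggested by the higher Verlinde categories of [BEO], [C] and [N], and (4.4) by the geometric picture of [AHR]. The proofs do not depend on those theories.

## 1° Contraction and tilting modules

From now on $p$ is odd. Notation follows [J], and the Borel subgroup $B$ is negative. Modules are finite-dimensional, apart from symmetric algebras, Weyl algebras and their ideals.

**(1.1)** Let $\operatorname{gfd}M$ be the least $d\geq 0$ such that $\operatorname{Ext}^i_G(\Delta(\mu),M)=0$ for all $\mu$ and all $i>d$. It is zero exactly when $M$ has a good filtration. It is subadditive on tensor products and does not increase on restriction to a Levi subgroup [J, II.4]. If $M$ has a finite left resolution with $\operatorname{gfd}M_i\le d+i$, then $\operatorname{gfd}M\le d$.

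We use the following facts from [GK].

(i) The space $M^\phi$ is $\bigoplus_\lambda M_{p\lambda}$, and for simple $\alpha$ the divided power $x_{\pm\alpha}^{(k)}$ acts on it as $x_{\pm\alpha}^{(pk)}$. Hence, for the derived group $G'$ of a standard Levi subgroup, $M^\phi|_{G'}$ is a summand of $(M|_{G'})^\phi$.

(ii) Contraction is exact and commutes with duality, and $(M\otimes M'^{[1]})^\phi\simeq M^\phi\otimes M'$.

(iii) There is a natural isomorphism $M^\phi\simeq\operatorname{Hom}_{G_1}(\mathrm{St},\mathrm{St}\otimes M)^{[-1]}$.

The exact functors $\mathrm{St}\otimes(?)^{[1]}$ and $\operatorname{Hom}_{G_1}(\mathrm{St},?)^{[-1]}$ preserve good filtrations and tilting modules [A2]. Thus $\operatorname{gfd}M^\phi\le\operatorname{gfd}(\mathrm{St}\otimes M)$. Moreover, if $K$ is another simply connected semisimple group and $\mathrm{St}_G\otimes M$ is tilting for $G\times K$, then so is the contraction of $M$ with respect to $G$.

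**(1.2)** For an indecomposable tilting $K$-module $T$, let $m_T(M)$ be the quotient of $\operatorname{Hom}_K(T,M)$ by the maps that are not split injections. This is a $\Bbbk$-linear functor, and its dimension is the multiplicity of $T$ as a summand of $M$. On $G\times K$-modules it takes values in $G$-modules. It commutes with all operations defined by elements of $\operatorname{Dist}(G)$, including contraction.

The category $D^b(K)$ is the bounded homotopy category of tilting modules. For a tilting complex $X$, the multiplicity of $T$ in degree $i$ of the associated minimal complex is $\dim H^im_T(X)$. The minimal complex of a module with a good filtration lies in degrees $\le0$.

Let $\mathcal I$ be the class of summands of modules $\mathrm{St}\otimes T$ with $T$ tilting. Its indecomposables are the $T((p-1)\rho+\mu)$ with $\mu$ dominant [J, II.E.8]. The minimal complex of any $\mathrm{St}\otimes X$ has its terms in $\mathcal I$.

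**(1.3)** For $\mathrm{SL}_2$ write $\chi_j=\operatorname{ch}\nabla(j)$. One has
$$T(p-1+a+pb)=T(p-1+a)\otimes T(b)^{[1]}\qquad(0\le a<p).$$
The value of $\operatorname{ch}T(j)$ at $e^{\pi i/p^s}$ is positive for $j<p^s-1$. For $j\ge p^s-1$ it is zero, and $T(j)$ is projective over the $s$-th Frobenius kernel.

**(1.4)** Let $N>0$ be even, $2b=Np$ and $n\ge2b$. Let $\mathcal C$ be the category of $\mathrm{SL}_n$-modules whose composition factors have highest weights $\le2\omega_b$. It is the module category of a finite-dimensional quotient of $\operatorname{Dist}(\mathrm{SL}_n)$, and its Ext groups are those of $\mathrm{SL}_n$ [J, II.A]. Its simple objects are
$$D_j=L(\omega_{b-j/2}+\omega_{b+j/2}),\qquad j=0,2,\dots,2b,$$
where $\omega_0=\omega_n=0$. In particular $D_{2b}=\bigwedge^{2b}\Bbbk^n$.

Let $V$ be a plane. The module $\Omega=\bigwedge^{2b}(\Bbbk^n\otimes V)$ is tilting for each of $\mathrm{SL}_n$ and $\mathrm{SL}(V)$, and $m_{T(j)}(\Omega)=D_j$ ([D], [MP]).

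**Lemma.** *One has $\operatorname{Ext}^i(D_{2b},D_j)=0$ for $i>N$. For $j\le p-2$, this group is zero unless $(i,j)=(N,0)$, when it is $\Bbbk$. The same holds for $\operatorname{Ext}^i(D_j,D_{2b})$.*

*Proof.* The functor $\operatorname{Hom}_{\mathrm{SL}_n}(?,\Omega)$ turns a projective resolution of $D_{2b}$ in $\mathcal C$ into a tilting coresolution of $\operatorname{Hom}(D_{2b},\Omega)=\Delta(Np)$. So $\dim\operatorname{Ext}^i(D_{2b},D_j)$ is the multiplicity of $T(j)$ in degree $i$ of the minimal complex of $\Delta(Np)$. This complex has length at most $N$, since only $N$ smaller dominant weights are linked to $Np$.

For $a\ge1$ and $0\le c\le p-2$, translation off a wall gives
$$0\to\Delta(ap+c)\to T(p+c)\otimes\Delta(a-1)^{[1]}\to\Delta(ap-2-c)\to0.$$
The minimal complex of the middle term lies in $\mathcal I$. Using $N$ such sequences we pass from $\Delta(Np)$ to $\Delta(0)$, which proves the second assertion. The last follows by contravariant duality. ∎

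## 2° Truncated symmetric algebras

**(2.1)** Let $V,V'$ be planes, and give $U=V\otimes V'$ its natural symmetric form. Put
$$H=\mathrm{SL}(V)\times\mathrm{SL}(V'),\qquad K=\mathrm{SL}(U).$$
The $\bigwedge^aU$ are tilting for $H$. Hence restriction from $K$ to $H$ preserves tilting modules, and so good filtrations. Write $\mathrm{St}_V$ and $\mathrm{St}_{V'}$ for the Steinberg modules of the two factors of $H$.

For a vector space $E$ put $\bar S(E)=S(E)/(v^p:v\in E)$. We take
$$E=\Bbbk^n\otimes U,\qquad \mathcal W=\bar S(E)=\bar S(U)^{\otimes n}.$$
The graded pieces of $\mathcal W$ are simple $\mathrm{GL}(E)$-modules, so $\mathcal W$ is isomorphic to its contravariant dual.

The Weyl algebra $\mathcal A$ of the symplectic space $E\oplus E^*=\Bbbk^{2n}\otimes U$ acts on $\mathcal W$. The map $\mathcal A\to\operatorname{End}\mathcal W$ is onto, and its kernel $\mathcal J$ is generated by the $v^p$ with $v\in E\oplus E^*$. So $\mathrm{Sp}(E\oplus E^*)$ acts projectively on $\mathcal W$. This action lifts to a linear one because the group is simply connected. On $\mathrm{GL}(E)$ it is the natural action twisted by $\det^{-(p-1)/2}$.

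Thus $\mathcal W$ is an $\mathrm{Sp}_{2n}\times H$-module as well as an $\mathrm{SL}_n\times K$-module. As an $H$-module, its $\mathrm{Sp}_{2n}$-weight space of weight $(\mu_1,\dots,\mu_n)$ is $\bigotimes_i\bar S^{2p-2-\mu_i}U$.

**(2.2)** Consider the four coordinates of $\mu+\rho$ modulo $p$, for a weight $\mu$ of $K$. Let $\mathcal B_2$ be the sum of the blocks where they form two distinct pairs. Let $\mathcal B_3$ be the sum of the blocks where at least three are equal. Both are stable under tensoring with Frobenius twists.

**Proposition.**

(i) *$\mathrm{St}_{\mathrm{SL}_n}\otimes\mathrm{St}_H\otimes\mathcal W$ is tilting for $\mathrm{SL}_n\times H$.*

(ii) *$\mathrm{St}_V\otimes\mathcal W$ is tilting for $H$.*

(iii) *The component of $\mathcal W$ in $\mathcal B_2$ is tilting for $K$.*

(iv) *If $Z\in\mathcal B_3$ is tilting, then $\mathrm{St}_{\mathrm{SL}_n}\otimes Z\otimes\mathcal W$ is tilting for $\mathrm{SL}_n\times K$.*

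*Proof.* By self-duality it suffices to find good filtrations. For $\mathrm{SL}_n\times K$, the module $S(E)$ has a good filtration, and $\bigwedge^iE$ has a filtration with factors $\nabla(\nu)\boxtimes\Delta(\nu')$, where $|\nu|=i$ [ABW]. We use the Koszul resolution
$$\cdots\to(\textstyle\bigwedge^iE)^{[1]}\otimes S(E)\to\cdots\to S(E)\to\mathcal W\to0. \tag{1}$$

(i) The exact sequences
$$0\to\textstyle\bigwedge^iE\to\bigwedge^{i-1}E\otimes S^1E\to\cdots\to S^iE\to0$$
give $\operatorname{gfd}\bigwedge^iE\le i-1$ for $i\ge1$, by induction. The same bound holds for $\mathrm{St}\otimes(\bigwedge^iE)^{[1]}$. By (1), both $\mathrm{St}\otimes\mathcal W$ and $\mathrm{St}\otimes\ker(S(E)\to\mathcal W)$ have good filtrations.

(ii) The $H$-module $\bigwedge^iE$ is a sum of modules $T(a)\boxtimes T(a')$ with $a'\le i$. Now $\mathrm{St}_V\otimes T(a)^{[1]}$ is tilting, $T(a')$ is a summand of $V'^{\otimes a'}$, and $\operatorname{gfd}V'^{[1]}=1$. Hence $\operatorname{gfd}(\mathrm{St}_V\otimes(\bigwedge^iE)^{[1]})\le i$, and (1) applies.

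(iii) Let $\nabla(\mu)$ lie in $\mathcal B_2$ or $\mathcal B_3$, and let $c_1>\dots>c_4$ be the coordinates of $\mu+\rho$. In $D^b(K)$, the module $\nabla(\mu)\otimes(\bigwedge^aU)^{[1]}$ is an iterated extension of the objects
$$R\operatorname{ind}_B^K\Big(\mu+p\sum_{i\in S}\varepsilon_i\Big),\qquad |S|=a.$$
Sort the new coordinates by adjacent transpositions. Each transposition exchanges two entries that differ by less than $p$. By [J, II.5.4], the object is therefore zero or of the form $\nabla(\mu')[-l]$. Here $l$ counts the pairs $i\in S$, $j\notin S$ with $c_i<c_j<c_i+p$.

At most two residues occur, so $l\le a$. In $\mathcal B_3$ every such pair involves the exceptional coordinate, so $l\le1$. Thus tensoring with $(\bigwedge^aU)^{[1]}$ raises gfd by at most $a$ on $\mathcal B_2$, and by at most $1$ on $\mathcal B_3$. Projecting (1) to $\mathcal B_2$ proves (iii).

(iv) Let $\Gamma^d$ denote divided powers. By induction, the exact sequence
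$$0\to\Gamma^dU\to\Gamma^{d-1}U\otimes\textstyle\bigwedge^1U\to\cdots\to\bigwedge^dU\to0$$
shows that tensoring with $(\Gamma^dU)^{[1]}$ raises gfd by at most $d$ on $\mathcal B_3$. Each $\Delta(\nu')$ with $|\nu|=i$ has a finite projective resolution over the Schur algebra. Its terms are summands of sums of tensor products of divided powers of total degree $i$. Hence $\operatorname{gfd}(Z\otimes\Delta(\nu')^{[1]})\le i$. It follows that $\operatorname{gfd}(\mathrm{St}_{\mathrm{SL}_n}\otimes Z\otimes(\bigwedge^iE)^{[1]})\le i$, and (1) applies again. ∎

**(2.3) Proposition.**

(i) *Let $T=T(a)\boxtimes T(a')$ with $a,a'\ge p-1$ and $a\ne a'$. Then $m_T(\mathcal W)$ is zero or a restricted simple $\mathrm{Sp}_{2n}$-module.*

(ii) *Let $T\in\mathcal I$ be an indecomposable $K$-module. Then $m_T(\bar S^dE)$ is zero or a restricted simple $\mathrm{SL}_n$-module.*

*Proof.* We work with $H$ in (i) and with $K$ in (ii). The associated graded of $\mathcal J$ is the kernel of $S(E\oplus E^*)\to\bar S(E\oplus E^*)$. The argument of (2.2.i) shows that $\mathrm{St}\otimes\mathcal J$ has a good filtration. Thus $\operatorname{Ext}^1(T\otimes T^*,\mathcal J)=0$.

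An equivariant endomorphism of $\mathcal W$ that factors through $T$ is the image of the identity under a module map $T\otimes T^*\to\operatorname{End}\mathcal W$. It therefore lifts to an invariant $\psi\in\mathcal A$. Sums of such endomorphisms induce all linear endomorphisms of the multiplicity space.

In (i), let $\sigma\in\mathrm O(U)$ exchange the two tensor factors. Then $\sigma(\psi)$ acts through $T(a')\boxtimes T(a)$, hence as zero on $m_T(\mathcal W)$. So we may replace $\psi$ by the $\mathrm O(U)$-invariant $\psi+\sigma(\psi)$. In (ii) we replace $\psi$ by its component of degree zero, which is $\mathrm{GL}(U)$-invariant.

In both cases the invariants in $\operatorname{gr}\mathcal A$ are generated in degree two, by the first fundamental theorem of invariant theory [DP]. Up to scalars, the corresponding quadratic elements of $\mathcal A$ act as $\mathfrak{sp}_{2n}$, respectively $\mathfrak{gl}_n$. So the multiplicity space is zero or simple over this Lie algebra. Steinberg's tensor product theorem gives the result. ∎

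**(2.4)** Put $A=\bar S^{p-2}U$ and $C=\bar S^{2p-2}U$, so that $\bar S^{3p-2}U\simeq A^*$. The contraction of $\mathcal W$ for $\mathrm{Sp}_{2n}$ is
$$\mathcal V=(A\oplus C\oplus A^*)^{\otimes n}.$$
Let $\mathcal V^d$ be its part of degree $n(p-2)+pd$. It is an $\mathrm{SL}_n\times K$-summand of the $\mathrm{SL}_n$-contraction of $\bar S^{n(p-2)+pd}E$. In the situation of (1.4), $\mathcal V^{2b}$ lies in $\mathcal C$. Primed characters below refer to $\mathrm{SL}(V')$, and $T(j)$ refers to $\mathrm{SL}(V)$.

**Lemma.** *As characters of $\mathrm{SL}_n\times H$,*
$$\operatorname{ch}\mathcal V^{2b}\equiv(\operatorname{ch}A)^n\sum_j\operatorname{ch}D_j\cdot\operatorname{ch}T(j)^{[1]}\pmod{\chi'_{p-1}}.$$

*Proof.* Put $\pi=\chi'_{p-2}$ and $v=\operatorname{ch}V^{[1]}$. For $0\le j\le p-2$ one has $\chi_{2p-2-j}-\chi_j=v\chi_{p-2-j}$ and
$$\chi'_{2p-2-j}\equiv-\chi'_j,\qquad\pi\chi'_j\equiv\chi'_{p-2-j},\qquad\operatorname{ch}V'^{[1]}\equiv-2\pi.$$
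Since $\operatorname{ch}S^aU=\sum_{0\le i\le a/2}\chi_{a-2i}\chi'_{a-2i}$, we get $\operatorname{ch}S^{2p-2}U\equiv-\pi v\operatorname{ch}A$. Therefore
$$\operatorname{ch}C=\operatorname{ch}S^{2p-2}U-\operatorname{ch}U^{[1]}\operatorname{ch}A\equiv\pi v\operatorname{ch}A.$$
So $\operatorname{ch}\mathcal V^{2b}$ is congruent to the part of degree $2b$ of $(\operatorname{ch}A)^n\prod_i(1+\pi vx_i+x_i^2)$. As $\pi^2\equiv1$, this is $(\operatorname{ch}A)^n\operatorname{ch}\bigwedge^{2b}(\Bbbk^n\otimes V^{[1]})$. Now apply (1.4). ∎

## 3° Symplectic groups

**(3.1) Theorem.** *Let $p$ be odd, $r\ge1$, $n=2rp$ and $G=\mathrm{Sp}_{2n}$. For the restricted weight*
$$\lambda=\tfrac{p-1}{2}\,(\omega_{n-2}+2\omega_{n-1}+\omega_n)$$
*one has $\operatorname{gfd}L(\lambda)^\phi\ge2r-1$. In particular $L(\lambda)^\phi$ has no good filtration.*

The smallest instance is $L(\omega_4+2\omega_5+\omega_6)$ for $\mathrm{Sp}_{12}$ in characteristic $3$.

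**(3.2)** We use (1.4) with $N=2r$ and $2b=n$, so that $D_{2b}=\Bbbk$. For a $G$-module $M$ put
$$\mathsf h^i(M)=H^i(\mathrm{SL}_n,(M^\phi)_0),$$
where the subscript denotes invariants under the centre of the Levi subgroup $\mathrm{GL}_n$. These functors have long exact sequences, and $\mathsf h^i(M)\ne0$ implies $\operatorname{gfd}M^\phi\ge i$. If all weights of $M$ have coordinates of absolute value $<2p$, then $(M^\phi)_0\in\mathcal C$, so $\mathsf h^i(M)=0$ for $i>N$. This applies to all the $G$-modules below.

Consider the $H$-modules
$$T_0=\mathrm{St}_V\boxtimes T(0),\qquad T_1=\mathrm{St}_V\boxtimes T(2p-2),\qquad T_2=\mathrm{St}_V\boxtimes T(2p),$$
and put $F_i=m_{T_i}(\mathcal W)$. Let $\mathcal W_0$ be the component of $\mathcal W$ in their common linkage class. It has the form $\mathrm{St}_V\otimes M$, so it is a $G\times H$-summand of $\mathrm{St}_V^{\otimes2}\otimes\mathcal W_0$. By (2.2.ii) it is tilting for $H$.

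**Lemma.** (i) *$F_1\simeq L(\lambda)$.* (ii) *$\mathsf h^N(F_0)$ and $\mathsf h^N(F_0^*)$ are nonzero.*

*Proof.* (i) Put $q=(p-1)/2$, so that $\lambda=(4q,\dots,4q,3q,q)$. The $\lambda$-weight space of $\mathcal W$ is $\bar S^qU\otimes\bar S^{3q}U$. Its largest $\mathrm{SL}(V')$-weight is $4q=2p-2$. The corresponding weight space is $L(q)\otimes L(q)$ for $\mathrm{SL}(V)$, and this contains $\mathrm{St}_V$. As $\mathcal W_0$ is tilting, $\lambda$ is a weight of $F_1$.

By (2.3), $F_1=L(\mu)$ with $\mu\ge\lambda$ restricted. All $\mu_i$ are at most $4q$. Hence $\mu_i=4q$ for $i\le n-2$, while $\mu_{n-1}\ge3q$ and $\mu_{n-1}+\mu_n\ge4q$. The $\mathrm{SL}(V')$-weight $4q$ occurs in $\mathcal W_\mu$, which forces $\mu_{n-1}+\mu_n\le4q$. Finally $\mu_{n-1}-\mu_n\le2q$, so $\mu=\lambda$.

(ii) In (2.4), take the coefficient of $\operatorname{ch}T_0$ in the basis of tilting characters of $H$. This coefficient vanishes on multiples of $\chi'_{p-1}$. We obtain $\operatorname{ch}(F_0^\phi)_0=\sum_jc_j\operatorname{ch}D_j$, where $c_j$ is the coefficient of $\operatorname{ch}T_0$ in $\operatorname{ch}(A^{\otimes n}\otimes T(j)^{[1]})$.

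Only summands $(\mathrm{St}_V\otimes T(a)^{[1]})\boxtimes T(0)$ of $A^{\otimes n}$ contribute to $c_j$. They do so through the trivial summands of $T(a)\otimes T(j)$, so $c_j=0$ for $j\ge p-1$. Also $c_0>0$, because $V\boxtimes V'$ is a summand of $A$ and $n\ge p-1$ is even.

By (1.4), the composition factors of $(F_0^\phi)_0$ have cohomology only in degree $N$, and $\dim\mathsf h^N(F_0)=c_0$. The same holds for $F_0^*$, which has the same character. ∎

**(3.3) Lemma.** *There is a $G$-module $Z$ such that $Z^\phi$ is tilting for $\mathrm{SL}_n$, and $Z$ has a filtration with factors $F_0,F_1,F_1,F_2$ in some order.*

*Proof.* Put $f(M)=m_{\mathrm{St}_H}(\mathrm{St}_{V'}\otimes M)$ and $Z=f(\mathcal W_0)$. The module $\mathrm{St}_{V'}\otimes\mathcal W_0^\phi$ is a summand of $\mathrm{St}_V\otimes\mathrm{St}_H\otimes\mathcal W^\phi$. It is therefore tilting for $\mathrm{SL}_n\times H$, by (2.2.i) and (1.1). Hence $Z^\phi=f(\mathcal W_0^\phi)$ is tilting for $\mathrm{SL}_n$.

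A composition series of $Z$ over $\operatorname{End}_H(\mathcal W_0)$ is $G$-stable. Applying a primitive idempotent shows that each simple module $m_T(\mathcal W_0)$ occurs in it $\dim f(T)$ times.

Let $T=T(a)\boxtimes T(a')$. Then $f(T)=0$ unless $a=p-1$. In that case $\dim f(T)$ is the number of trivial summands of $T(a')^\phi$, by (1.1.iii). Here $a'\equiv0$ or $-2$ modulo $2p$. For $i\ge1$, (1.3) gives
$$T(2ip-2)^\phi=T(2i-2)^{\oplus2},\qquad T(2ip)^\phi=T(1)\otimes T(2i-1).$$
So the number is $1,2,1$ for $a'=0,\,2p-2,\,2p$ respectively, and zero otherwise. ∎

**(3.4)** We can now prove the theorem. Both $Z$ and $Z^*$ have $\mathsf h^N=0$, and $F_1$ is self-dual. After dualizing the filtration if necessary, we may assume that the factor $F_2$ lies below $F_0$. There is then a submodule $Z'\subset Z$ that maps onto $F_0$, with $Z/Z'$ filtered by copies of $F_1$.

Since $\mathsf h^{N+1}=0$, the group $\mathsf h^N(Z')$ maps onto $\mathsf h^N(F_0)\ne0$. The exact sequence
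$$\mathsf h^{N-1}(Z/Z')\to\mathsf h^N(Z')\to\mathsf h^N(Z)=0$$
gives $\mathsf h^{N-1}(Z/Z')\ne0$. Hence $\mathsf h^{N-1}(L(\lambda))\ne0$. ∎

## 4° Special linear groups

In this section $p\ge5$.

**(4.1) Theorem.** *For every sufficiently large even $N$, the group $\mathrm{SL}_{Np+2}$ has a restricted simple module $L$ with $\operatorname{gfd}L^\phi\ge N-12p+24$.*

We shall compute certain Ext groups of a contracted simple module as $H^*m_Q(X)$, for a tilting complex $X$ over $K=\mathrm{SL}_4$ and a fixed $Q\in\mathcal I$. The task is then to find $Q$ in a negative degree of the minimal complex of $X$.

**(4.2)** Choose the basis $v_1\otimes v_1',\ v_2\otimes v_1',\ v_1\otimes v_2',\ v_2\otimes v_2'$ of $U$, and call it $u_1,\dots,u_4$. Let $x\in\operatorname{Lie}B$ send $u_i$ to $u_{i+1}$ and $u_4$ to $0$. Let $y\in\operatorname{Lie}B$ be the square of the matrix $x$.

The group $\mathbb G_a=\{\exp(sx)\}$ lies in a principal $\mathrm{SL}_2$ acting irreducibly on $U$. Tilting $K$-modules restrict to tilting modules for this $\mathrm{SL}_2$, since the $\bigwedge^aU$ do. The divided power $x^{(p)}\in\operatorname{Dist}(\mathbb G_a)$ commutes with $y$. For an indeterminate $t$ put
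$$z=x^{(p)}+ty,\qquad\text{so that } z^p=0.$$
Restriction to $z$ gives a triangulated functor $\alpha$ from $D^b(K)$ to the stable module category of $\Bbbk((t))[z]/(z^p)$. We use three standard facts.

(a) Let $z'$ be $x$, $x^{(p)}$, $z$, or the operator $x_0^{(p)}+y$ of (4.5). Then $z'$ acts freely on $M\otimes M'$ if and only if it acts freely on one of the factors [FP, Prop. 3.2]. Indeed, each is a $\pi$-point of a product of Frobenius kernels of $\mathbb G_a$.

(b) If two coordinates of $\mu+\rho$ are congruent modulo $p$, then $x$ acts freely on $\nabla(\mu)$. If three are congruent, then $y$ acts freely on it [NPV, Th. 6.2.1]. Freeness is an open condition, so $\alpha$ kills $\mathcal B_3$.

(c) An indecomposable tilting module is simple or $x$-free. Indeed, if its highest weight is not in the bottom alcove, it is a summand of some $\nabla(\mu)\otimes T$ with $\mu$ on the upper wall of that alcove.

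Put $L_0=\nabla((p-2)\omega_2)$. The good filtration factors of $A\otimes A$ are the $\nabla(p-2+j,p-2-j,0,0)$ with $0\le j\le p-2$. Only $L_0$ lies in $\mathcal B_2$. So $L_0$ is a summand of $A\otimes A$, and it is simple and tilting.

The tilting module conjecture holds for $K$, since $p\geq 2h-4=4$ [BNPS3]. Thus each indecomposable of $\mathcal I$ has the form $Q'\otimes T^{[1]}$, where $Q'\in\mathcal I$ is an indecomposable projective $K_1$-module [J, II.E.9]. Let $Q\in\mathcal I$ be the one with $K_1$-head and socle $L_0$. Taking $K_1$-heads, every map from $\mathcal I$ to $L_0$ factors through $Q\to L_0$. Dually, every map from $L_0$ to $\mathcal I$ factors through $L_0\to Q$.

**(4.3) Lemma.** *Let $X$ be a bounded complex of tilting modules. Let $\gamma:X\to L_0[e]$ be a chain map whose component $g:X^{-e}\to L_0$ factors through $\mathcal I$. If $\alpha(\gamma)\ne0$, then $Q$ is a summand of $X^{-e}$.*

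*Proof.* Put $M=(\mathrm{St}\otimes\mathrm{St})/\Bbbk$ and $Q^i=L_0\otimes M^{\otimes i}\otimes\mathrm{St}\otimes\mathrm{St}$. Then $L_0\to Q^\bullet$ is a coresolution by modules in $\mathcal I$, and it splits after tensoring with $\mathrm{St}$. Let $g'\in\operatorname{Hom}_{K_1}(X^{-e},Q^0)$ be the invariant defined by $g$.

*First suppose that $\Bbbk g'$ is a $K$-summand.* Since $L_0\to Q^0$ factors through $Q$, some invariant linear form on $\operatorname{Hom}_{K_1}(X^{-e},Q)$ is nonzero on the composite $X^{-e}\to L_0\to Q$. Invariants and coinvariants of projective $K_1$-modules are naturally isomorphic. So this form is $f\mapsto\tau(f\circ k)$, for some $k\in\operatorname{Hom}_K(Q,X^{-e})$ and some linear form $\tau$. In particular $gk\ne0$.

Lift $g$ to $\tilde g:X^{-e}\to Q$. Then $\tilde gk$ is nonzero on the simple head of $Q$, hence invertible. So $Q$ is a summand of $X^{-e}$.

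*Now suppose that $\Bbbk g'$ is not a summand.* We show that $\alpha(\gamma)=0$. Let $\Gamma$ be the product of $K_1$ with the second Frobenius kernel of $\mathbb G_a$, so that $\Gamma/K_1\simeq\mathbb G_{a,1}$. Let $\theta\in H^2(\mathbb G_{a,1},\Bbbk)$ be the periodicity class.

Fix $m\ge1$, and let $R$ be the total complex of $\operatorname{Hom}_{K_1}(X,Q^{<m})^{[-1]}$. By (1.1) it is a bounded complex of tilting modules. There is a spectral sequence
$$E_1^{ij}=H^j(\mathbb G_{a,1},R^i)\ \Longrightarrow\ \operatorname{Hom}_{D^b(\Gamma)}(X,Q^{<m}[i+j]).$$
It is graded by the torus of the principal $\mathrm{SL}_2$. Normalize the grading so that $x$ acts on $R$ with weight $-2$. Then $\theta$ has weight $2p$.

For $j>0$, only the $\mathrm{SL}_2$-summands $L(a)$ of $R^i$ with $a\le p-2$ contribute to $E_1^{ij}$. They contribute the weight $jp-a$ for even $j$, and $(j-1)p+a+2$ for odd $j$. So all weights of $E_1^{ij}$ are at most $jp$.

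By (c), $g'$ lies in an $x$-free summand of $R^e$. Hence, for $k>0$, the image of $\theta^k\gamma$ in the abutment lies in filtration $>e$. It has weight $2kp$ and total degree $e+2k$. For large $k$, the terms with $i>e$ in this degree have $0<j<2k$, so the image is zero. Thus $\theta^k\gamma$ factors over $\Gamma$ through a shift of the connecting morphism
$$\eta_m:L_0\otimes M^{\otimes m}[-m]\to L_0.$$

The morphism $\eta_m$ is a composite of $m$ classes of $\mathrm{St}$-split short exact sequences. We claim that such a sequence splits over $\Bbbk[x^{(p)}]$. By Weyl's formula, the character of $\mathrm{St}|_{\mathrm{SL}_2}$ does not vanish at $e^{\pi i/p^2}$. So $\mathrm{St}|_{\mathrm{SL}_2}$ has a summand $T(a)$ with $a<p^2-1$. By (1.3), $T(p-1)$ is a summand of some $T(a)\otimes M'$, so the sequence is $T(p-1)$-split.

Evaluation at a highest weight vector $v$ of $T(p-1)$ identifies $\operatorname{Hom}_{\mathbb G_{a,1}}(T(p-1),M')$ with $M'$. It respects the action of $x^{(p)}$, by the computation used in [GK, 2.3]:
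$$(x^{(p)}f)(v)=\sum_{i<p}(-1)^i\binom pi x^{(p)}f(v)=x^{(p)}f(v).$$
The claim follows.

Finally, $\alpha$ factors through the stable category of $\Bbbk[[t]][z]/(z^p)$-modules that are free of finite rank over $\Bbbk[[t]]$. Morphism groups there are finitely generated over $\Bbbk[[t]]$. By (a), the cone of $\theta$ on any module is projective there, so $\theta$ acts invertibly. An extension that splits at $t=0$ has class divisible by $t$, so $\eta_m$ is divisible by $t^m$. Hence $\gamma$ is divisible by every power of $t$, and so it vanishes in this category. ∎

**(4.4)** Let $P\supset B$ be the stabilizer of $U'=\langle u_3,u_4\rangle$. Put $U''=U/U'$, so that $\bigwedge^2U''=\omega_2$ and $\bigwedge^2U'=-\omega_2$. Let $\mathfrak u$ be the abelian Lie algebra of the unipotent radical of $P$, and let $\Sigma=\operatorname{ind}_B^P((p-1)\rho)$. For $M\in D^b(P)$ define
$$Y(M)=R\operatorname{ind}_B^K((p-1)\rho\otimes M)=R\operatorname{ind}_P^K(\Sigma\otimes M),\qquad Y_m=Y(m\omega_2).$$
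By [J, II.5.4], $Y_{1-2p}=L_0[-1]$. We shall use the costandard module
$$Y=Y_{6p^2-2p+1}.$$
Let $\mathcal D\subset D^b(K)$ be the thick subcategory generated by the $Z\otimes T$, with $Z\in\mathcal B_3$ and $T$ both tilting. It is a tensor ideal containing $\mathcal B_3$, and $\alpha$ kills it.

**Lemma.**

(i) *$Y\simeq L_0[12p-1]$ in $D^b(K)/\mathcal D$.*

(ii) *$\alpha(L_0)\ne0$.*

(iii) *There is a morphism $\delta:Y\to L_0[23]$ in $D^b(K)$ with $\alpha(\delta)$ invertible.*

(iv) *The term of degree $-23$ in the minimal complex of $Y$ lies in $\mathcal I$.*

*Proof.* (i) Let $k\ge-1$. Tensor the exact sequence
$$0\to S^2U'\to U'\otimes U\to\textstyle\bigwedge^2U\to\omega_2\to0$$
with $kp\omega_2$ and apply $Y(?)$. The two middle terms land in $\mathcal D$. So do the weights $2\varepsilon_3$ and $2\varepsilon_4$ of $S^2U'$, whose remaining weight is $-\omega_2$. Hence
$$Y_{kp+j}\simeq Y_{kp-j}[2]\quad\text{modulo }\mathcal D$$
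for $j=1$. The weights $(p-1)\rho+(kp+j)\omega_2$ with $0<j<p$ lie in one facet. Translation functors [J, II.7.11] therefore give the same relation for $j=p-1$. Combining the two, $Y_{kp+1}\simeq Y_{(k-2)p+1}[4]$ for $k\ge0$. Apply this $3p$ times.

(ii) Suppose that $\alpha(L_0)=0$. By the proof of (i) and by translation, $\alpha(Y_m)=0$ for all $m\ge0$.

Write $u_{ij}=u_i\wedge u_j$. The span $M$ of $u_{13}$, $u_{14}+u_{23}$, $u_{24}$, $u_{34}$ in $\bigwedge^2U$ is stable under $\mathbb G_a$ and $y$. On the Plücker quadric $K/P$, these four forms cut out a scheme of length two at the base point. For $m\ge4$, their Koszul complex has terms $\bigwedge^iM\otimes Y_{m-i}$. By Kempf vanishing, it resolves an extension $M'$ of $\Sigma$ by $\Sigma$.

By (a), $M'$ is $z$-free. But $y$ kills $\Sigma$, and $(x^{(p)})^2$ kills it for weight reasons. So $z^4M'=0$, which is impossible for $p\ge5$.

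(iii) Let $\mathcal N\subset D^b(P)$ be the thick tensor ideal generated by the $x$-free $K$-modules. By (b) it contains $S^aU$ for $a=p-3,\,p-2,\,p-1$. Consider the exact sequences
$$0\to\textstyle\bigwedge^2U'\otimes S^{a-2}U\to U'\otimes S^{a-1}U\to S^aU\to S^aU''\to0.$$
They show that $S^{p-1}U''\in\mathcal N$, and they give a morphism $S^{p-2}U''\to(-\omega_2)\otimes S^{p-4}U[2]$ with cone in $\mathcal N$.

The tensor square of $S^{p-2}U''$ is the sum of $(p-2)\omega_2$ and of modules in the ideal generated by $S^{p-1}U''$. We thus obtain a morphism $p\omega_2\to M_0[4]$ with cone in $\mathcal N$, where $M_0=(S^{p-4}U)^{\otimes2}$. In particular, as a module for $x$, $M_0$ is the sum of $\Bbbk$ and a free module.

The same argument for $U^*\to U'^*$ gives $p\omega_2\to M_0^*[4]$. The evaluation $M_0\otimes M_0^*\to\Bbbk$ has $x$-free kernel. So there is a morphism $2p\omega_2\to\Bbbk[8]$ with cone in $\mathcal N$.

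Take its third tensor power, twist by Frobenius, tensor with $(1-2p)\omega_2$, and apply $Y(?)$. This gives $\delta:Y\to Y_{1-2p}[24]=L_0[23]$. By the tensor identity, its cone lies in the thick ideal generated by the $M^{[1]}$ with $M$ an $x$-free $K$-module. On such a twist $z$ acts as $x$, so $\alpha$ kills the cone.

(iv) As a module for $\mathfrak u$ and the Levi subgroup of $P$, one has $\mathrm{St}\simeq\bar S(\mathfrak u)\otimes\Sigma$. So the $P$-equivariant Koszul complex $\bigwedge^\bullet\mathfrak u\otimes\mathrm{St}$ has homology $(\bigwedge^a\mathfrak u)^{[1]}\otimes\Sigma$ in degree $-a$. Consequently, modulo complexes with terms in $\mathcal I$, each $Y(M)$ is an iterated extension of the objects
$$Y\big(M\otimes(\textstyle\bigwedge^a\mathfrak u)^{[1]}\big)[a+1],\qquad1\le a\le4.$$

Start from $M=m\omega_2$ with $m=6p^2-2p+1$, and repeat this on each term until its total shift is at least $6p-6$. The resulting terms are
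$$Y(m\omega_2\otimes M'^{[1]})[s],\qquad6p-6\le s\le6p-2,$$
where $M'$ is a tensor product of modules $\bigwedge^{a_i}\mathfrak u$ and $s=\sum(a_i+1)$.

The module $M'$ is tilting for the Levi subgroup, and its weights satisfy $\langle\nu,\alpha_2^\vee\rangle\ge-s$. Thus $\Sigma\otimes m\omega_2\otimes M'^{[1]}$ has a good filtration for the Levi subgroup, with highest weights $(p-1)\rho+m\omega_2+p\nu$. These weights are dominant for $K$, since $m\ge ps$. So $Y(m\omega_2\otimes M'^{[1]})$ is a module with a good filtration.

It follows that $H^im_T(Y)=0$ whenever $T\notin\mathcal I$ and $i>6-6p$. Finally, $-23>6-6p$. ∎

**(4.5)** We now use (1.4) with $2b=Np$ and $n=2b+2$. Let $\mathcal V'$ be the component of $\mathcal V^{2b}$ in $\mathcal B_2$. Let $I^\bullet$ be the minimal injective coresolution of $D_{2b}$ in $\mathcal C$, and put
$$X=\operatorname{Hom}_{\mathrm{SL}_n}(\mathcal V',I^\bullet)^*.$$
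Its terms are sums of $K$-summands of $\mathcal V'$, so they are tilting by (2.2.iii). By (1.4) it lies in degrees $[-N,0]$.

**Lemma.**

(i) *There is a morphism $\epsilon:X\to L_0[N]$ with $\alpha(\epsilon)$ a split epimorphism.*

(ii) *For each $W\in\mathcal D$ there is an $i_0$, independent of $N$, such that $\operatorname{Hom}_{D^b(K)}(X,W[i])=0$ for $i\ge i_0$.*

*Proof.* (i) Let $I_j$ be the injective hull of $D_j$ in $\mathcal C$, and put $\mathcal V(j)=\operatorname{Hom}(\mathcal V^{2b},I_j)^*$. Its character is the coefficient of $\operatorname{ch}D_j$ in $\operatorname{ch}\mathcal V^{2b}$. We claim that $\alpha(\mathcal V(j))=0$ for $j\ge p-1$.

The $H$-module $\mathrm{St}_V\otimes\mathcal V(j)$ is tilting by (2.2.ii). By (2.4), its character vanishes at $(e^{\pi i/p^2},e^{\pi i/p})$. By (1.3), each of its summands $T(a)\boxtimes T(a')$ therefore has $a\ge p^2-1$ or $a'\ge p-1$.

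Let $x_c$ be obtained from $x$ by multiplying the entry $u_2\mapsto u_3$ by $c$. Then $x_0\in\mathfrak{sl}(V)$, while $y\in\mathfrak{sl}(V')$. So $x_0^{(p)}+y$ acts freely on $\mathrm{St}_V\otimes\mathcal V(j)$. It acts as zero on $\mathrm{St}_V$, hence freely on $\mathcal V(j)$ by (a). By openness, $x_c^{(p)}+y$ acts freely for some $c\ne0$. This operator is conjugate under the torus to $x^{(p)}+c^{-1}y$, and the claim follows.

By (1.4), $\alpha$ now kills every term of $X$ except $X^{-N}$. That term has the $\mathcal B_2$-component of $\mathcal V(0)$ as a summand. Since $D_0$ has the largest highest weight in $\mathcal C$, the module $\mathcal V(0)$ is the $2\omega_b$-weight space
$$\mathcal V(0)=(A^*)^{\otimes b}\otimes A^{\otimes(b+2)}.$$
This has $A\otimes A$, and so $L_0$, as a summand. Take for $\epsilon$ the projection $X^{-N}\to L_0$.

(ii) Let $Z\in\mathcal B_3$ be tilting. By (2.2.iv) and (1.1), $\mathcal V'\otimes Z^*$ is a sum of modules $T'\boxtimes T''$ with both factors tilting. Each $\operatorname{Hom}(T',I^\bullet)$ has cohomology only in degree zero, because $D_{2b}$ is tilting. Hence $X\otimes Z^*$ is isomorphic in $D^b(K)$ to a tilting module.

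Thus $\operatorname{Hom}(X,Z\otimes T[i])=0$ for $i\ne0$ and all tilting $T$. Each $W\in\mathcal D$ is built from such modules by finitely many shifts, cones and summands, and this gives (ii). ∎

**(4.6)** We can now prove the theorem. Represent the isomorphism (4.4.i) by a diagram
$$L_0[12p-1]\xleftarrow{\ s\ }Y'\xrightarrow{\ u\ }Y,$$
with both cones in $\mathcal D$. This diagram does not depend on $N$. For large $N$, (4.5.ii) allows us to lift $\epsilon$ through a shift of $s$. Composing with $u$ and $\delta$, we obtain
$$\gamma:X\to Y[N-12p+1]\to L_0[e],\qquad e=N-12p+24.$$
The morphism $\alpha(\gamma)$ is a split epimorphism onto a nonzero object, so it is nonzero.

Replace $X$ and $Y$ by their minimal complexes. The component $X^{-e}\to L_0$ of $\gamma$ factors through $Y^{-23}$, which lies in $\mathcal I$ by (4.4.iv). By (4.3), $Q$ is a summand of $X^{-e}$. Therefore
$$0\ne H^{-e}m_Q(X)=\operatorname{Ext}^e_{\mathrm{SL}_n}(m_Q(\mathcal V'),D_{2b})^*.$$

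Put $F=m_Q(\bar S^{n(p-2)+2bp}E)$. Then $m_Q(\mathcal V')$ is a summand of $F^\phi$. In particular $F\ne0$, so $F$ is restricted simple by (2.3). For $L=F^*$ we get $\operatorname{Ext}^e(D_{2b}^*,L^\phi)\ne0$. Since $D_{2b}^*$ is a Weyl module, $\operatorname{gfd}L^\phi\ge e$. ∎

## 5° Donkin's conjectures

**(5.1) Corollary.** *Let $G$ be simple and simply connected. Assume one of the following.*

(i) *$p$ is odd and $G$ has type $\mathrm C_l$ with $l\ge2p$.*

(ii) *$p\ge5$ and $G$ has type $\mathrm A_l$, $\mathrm B_l$ or $\mathrm D_l$, with $l$ sufficiently large in terms of $p$.*

*Then there is a restricted simple module $L$ such that neither $L^\phi$ nor $\mathrm{St}\otimes L$ has a good filtration. Donkin's tilting module conjecture is false for $G$. In each case, the largest value of $\operatorname{gfd}L^\phi$ over restricted simple $L$ tends to infinity with $l$.*

*Proof.* Let $G'$ be the derived group of a standard Levi subgroup, with set of simple roots $J$. Let $L(\lambda)$ be a restricted simple $G'$-module. By (1.1.i), $L(\lambda)^\phi$ is a direct sum indexed by the classes in $\mathbb ZJ/p\mathbb ZJ$ of the differences between $\lambda$ and its weights. Choose $\beta\in\mathbb ZJ$ whose class gives a summand of largest gfd.

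Extend $\lambda$ to a restricted weight $\tilde\lambda$ of $G$ with $\tilde\lambda-\beta$ divisible by $p$. The weight spaces $L(\tilde\lambda)_{\tilde\lambda-\nu}$ with $\nu\in\mathbb ZJ$ form a $G'$-summand isomorphic to $L(\lambda)$ [J, II.2.11]. So the chosen summand is also a summand of $L(\tilde\lambda)^\phi|_{G'}$. Hence
$$\operatorname{gfd}(\mathrm{St}\otimes L(\tilde\lambda))\ge\operatorname{gfd}L(\tilde\lambda)^\phi\ge\operatorname{gfd}L(\lambda)^\phi.$$
Now apply (3.1) or (4.1). Finally, the tilting module conjecture implies (D) [KN]. ∎

**(5.2) Remark.** The group $\mathrm{Sp}_{4p}$ has Coxeter number $4p$. A hypothesis $p\ge ch$ that guarantees (C), (D) or the tilting module conjecture for all groups must therefore have $c>1/4$. The known sufficient condition $p\ge2h-4$ thus has the correct order of magnitude. We have not determined the best constant. Statements (C) and (D) remain undecided here for $p=2$, and for types A, B and D when $p=3$.
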